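# The stochastic thin-film equation in two dimensions: nonlinear noise, Hölder continuity and global well-posedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Metzger and Grün constructed martingale solutions of the two-dimensional stochastic thin-film equation with mobility $u^2$ and a potential $F(u)\sim u^{-p}$, $p>2$. We extend existence to nonlinear noise, covering the mobilities $u^n$, $2\le n\le3$, and $u^3+bu^2$. For $u^2$ and $u^3+bu^2$ ($b>0$) our solutions are Hölder continuous. For these two mobilities and all sufficiently large $p$, we prove that the equation is globally well posed: the solution is pathwise unique, probabilistically strong, and strictly positive at all times. Neither the data nor the noise need be small.

## 1. Introduction

### 1.1 Setting

On $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ we consider the Itô equation
$$
du=\operatorname{div}\big(m(u)\nabla\pi+\kappa g'(u)^2\nabla u\big)\,dt+\sum_k\operatorname{div}(g(u)\psi_k)\,d\beta_k,\qquad u(0)=u_0. \tag{1.1}
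$$
Here $\pi=-\Delta u+F'(u)$, $g=\sqrt m$, $\kappa\ge0$, and the $\beta_k$ are independent Brownian motions. The case $\kappa=0$ is the thin-film equation with Itô noise. If $\sum\psi_k\otimes\psi_k=2\kappa I$ and $\sum\psi_k\operatorname{div}\psi_k=0$, then (1.1) is the equation with Stratonovich noise. We assume:

* **(M)** $m(s)=s^2a(s)$, where $a:(0,\infty)\to(0,\infty)$ is smooth and concave with $s^2|a''|\le Ca$. We say that $m$ is of *Navier type* if $a(0+)>0$.
* **(P)** $F\in C^2(0,\infty)$ and, for some $p>2$,
$$F\ge cs^{-p},\qquad |F'|\le C(s^{-p-1}+1),\qquad cs^{-p-2}-C\le F''\le C(s^{-p-2}+1).$$
We set $F=\infty$ on $(-\infty,0]$.
* **(N)** The vector fields $\psi_k$ satisfy $\sum_k\|\psi_k\|_{W^{2,\infty}}^2<\infty$.
* **(I)** $u_0$ is $\mathcal F_0$-measurable, and a.s. $u_0\in H^2$, $u_0>0$ and $\mathcal E(u_0)+\int u_0\le C_0$.

The energy and the dissipation are
$$\mathcal E(u)=\int\tfrac12|\nabla u|^2+F(u),\qquad \mathcal D(u)=\int m(u)|\nabla\pi|^2 .$$
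Conditions (P), (N) and (I) are implied by the hypotheses of [MG]. We take unit side lengths in order to quote [AS] verbatim; they play no role in our estimates.

We use the following observation, which goes back to [BF]. If $\alpha p>2$, then
$$u\ge0,\quad [u]_{C^\alpha}+\int u^{-p}\le M\quad\Longrightarrow\quad \min u\ge c(\alpha,p,M)>0. \tag{1.2}$$
Indeed, $\int_{B_{1/2}}(h+M|x|^\alpha)^{-p}dx\to\infty$ as $h\to0$. In particular, an $H^2$ function of finite energy is strictly positive.

A *martingale solution* on $[0,T]$ is an adapted process, on some stochastic basis, which has the prescribed initial law, solves (1.1) in distributions, and a.s. satisfies
$$u\in C([0,T];L^2)\cap L^2(0,T;H^2),\qquad \sup_{t\le T}\mathcal E(u)+\int_0^T\mathcal D(u)\,dt<\infty .$$
By (1.2), $\min u(t)>0$ for almost every $t$, so all terms make sense.

A *strong solution* up to a stopping time $\sigma$ is an adapted solution on the given stochastic basis which is strictly positive on $[0,\sigma)\times\mathbb T^2$ and has paths in $L^4_{\rm loc}([0,\sigma);H^3)\cap C([0,\sigma);B^2_{2,4})$. Note that $H^2\subset B^2_{2,4}\subset H^s\cap W^{1,q}$ for all $s<2$ and $q<\infty$.

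### 1.2 Previous results

In one dimension, existence was first proved by Fischer and Grün [FG] for $m=u^2$, and by Dareiotis, Gess, Gnann and Grün [DGGG] for nonlinear noise. Agresti and Sauerbrey [AS] proved local well-posedness in every dimension. In one dimension they also proved global well-posedness for sufficiently repulsive potentials.

In two dimensions the energy bounds $u$ neither from above nor from below, and much less is known.

* For $m=u^2$, Metzger and Grün [MG] constructed martingale solutions under (P), positive for almost every time. Sauerbrey [S] treated $m=u^2$ with $F=0$ and Stratonovich noise. These are the two-dimensional results listed in the recent overview [GOS, §2.7]. Both concern linear noise, and neither gives boundedness or uniqueness.
* For the deterministic equation without potential and $2-\sqrt{4/5}<n<3$, Cornalba, Fischer and Maringová Kokavcová [CFM] proved Hölder continuity by hole filling.

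### 1.3 New results

**Theorem 1 (all $p>2$).** Assume (M), (P), (N), (I), and let $T>0$. Then (1.1) has a martingale solution such that, for some $c>0$,
$$\mathbb E\exp\Big(c\sup_{t\le T}\mathcal E(u)+c\int_0^T\big(\mathcal D(u)+\|u\|_{H^2}^2\big)dt\Big)<\infty .$$
Its $C^{1/4}([0,T];H^{-1})$ norm has all moments. If $m$ is of Navier type, this solution is a.s. Hölder continuous on $[0,T]\times\mathbb T^2$, with a deterministic exponent.

For the second theorem put
$$K_F=\frac{\limsup_{s\to0}s^{p+2}F''(s)}{\liminf_{s\to0}s^{p+2}F''(s)} .$$
This is finite by (P). It equals $1$ for the usual potentials, such as $s^{-p}-s^{-2}+1$.

**Theorem 2 (global well-posedness).** For each $K\ge1$ there is a number $p_0(K)$, depending only on $K$, with the following property. Assume (M), (P), (N), (I), with $m$ of Navier type, $F$ smooth, $K_F\le K$ and $p\ge p_0(K)$.

* (a) Equation (1.1) has a unique strong solution on $[0,\infty)$. In particular, a.s. $0<\min_{[0,T]\times\mathbb T^2}u\le\max_{[0,T]\times\mathbb T^2}u<\infty$ for every $T$.
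* (b) Every martingale solution coincides with the strong solution that has the same initial value and the same Brownian motions.

Theorem 1 contains the existence statement of [MG], adds continuity under the same hypotheses, and extends existence to nonlinear noise, including the no-slip mobility $u^3$. Theorem 2(b) applies in particular to the solutions constructed in [MG]. To my knowledge, Theorem 2(a) is new even without noise.

The threshold $p_0$ is independent of the data, the noise and the mobility. I have not computed it, and I do not claim that it covers the Lennard-Jones exponent $p=8$. Uniqueness for small $p$, or for $m=u^3$, is not proved here.

### 1.4 Method

We bound a Morrey norm of the energy density. On a ball where this norm is almost attained, the energy must be concentrated near the centre. Lemma 5 shows that the dissipation then dominates the energy flux into the ball. A first-touching argument, in the spirit of [KNV], turns this into a $C^\alpha$ bound.

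Localized energy estimates also underlie [CFM]. The essential point here is the dependence on the potential: we obtain $\alpha\sim p^{-3/4}$, whereas (1.2) only needs $\alpha>2/p$.

## 2. Preliminaries

**Local theory.** We use the following special case of [AS, Theorem 1.6 and Proposition 1.8]. The parameters there are taken to be $(4,0,1,2)$ for existence and $(2+\varepsilon,0,\frac12,4)$ for the blow-up criterion.

> Let $m>0$ and $F$ be smooth on $(0,\infty)$, and assume (N) and (I). There is a maximal strong solution $(u,\sigma)$ with $\sigma>0$, and every strong solution is a restriction of it. For $\gamma>\frac12$ and $T<\infty$,
> $$\mathbb P\Big(\sigma<T,\ \sup_{t<\sigma}\|u\|_{B^\gamma_{4,\infty}}<\infty,\ \inf_{[0,\sigma)\times\mathbb T^2}u>0\Big)=0. \tag{2.1}$$

Solutions conserve the mass $\int u$.

**The mobility.** By (M), $a$ is nondecreasing, $sa'\le a$, and
$$c\min(s,1)\le a(s)\le C(1+s),\qquad |g^{(i)}(s)|\le Cs^{1-i}\sqrt{a(s)}\quad(i=0,1,2). \tag{2.2}$$
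If $m$ is of Navier type, concavity gives $a(t)/a(s)\le a(t-s)/a(0+)$ for $t>s$. Hence, for some $C_a\ge1$,
$$a(t)\le(2+C_a|t-s|)\,a(s)\qquad(s,t>0). \tag{2.3}$$

**The potential.** Let $A_-$ and $A_+$ be the lower and upper limits in the definition of $K_F$. Choose $\theta:(0,\infty)\to[A_-/2,2A_+]$, as regular as $F''$, with $\theta=s^{p+2}F''$ near $0$. Put
$$W(s)=\int_s^\infty(t-s)\theta(t)t^{-p-2}dt,\qquad V=F-W .$$
The functions $W''$, $(p+1)|W'|/s$ and $p(p+1)W/s^2$ all lie between $\frac12A_-s^{-p-2}$ and $2A_+s^{-p-2}$. Therefore
$$W>0,\qquad W'^2\le LWW'',\qquad W\le Ls^2W'',\qquad s|W'|\le\Lambda W, \tag{W1}$$
with $L=16K^2$ and $\Lambda=4Kp$ whenever $K_F\le K$. Moreover,
$$s^2W''\le CW,\qquad W\le CF,\qquad s^{-2}+sW\le C(1+W),\qquad |V''|\le C. \tag{W2}$$

In Sections 3–5, $W$ and $V$ are any smooth functions satisfying (W1) and (W2), with $F=W+V$ and $\Lambda\ge1$. The *structure constants* are $\kappa$ and the constants in (N), (I), (2.2), (W1), (W2), together with $C_a$ in Section 5. Our estimates depend on the coefficients only through these.

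**Notation.** We write
$$e=\tfrac12|\nabla u|^2+W(u),\qquad \mu=-\Delta u+W'(u),\qquad Q=|\nabla^2u|^2+W''(u)|\nabla u|^2,$$
$$\ell=Q+u^{-2}|\nabla u|^4+u^{-2}+u^2+W(u),\qquad \xi_k=\operatorname{div}(g(u)\psi_k).$$
For a weight $\chi\in H^1$ that is periodic or vanishes on the boundary, integration by parts gives
$$\int\chi Q=\int\chi\nabla u\cdot\nabla\mu-\int\nabla\chi\cdot\nabla^2u\,\nabla u. \tag{2.4}$$
By (N), (2.2) and (W2), we have pointwise
$$\sum_k\Big(|\nabla\xi_k|^2+(1+W''(u))\xi_k^2\Big)+\frac{g'(u)^4}{m(u)}|\nabla u|^2\le Ca(u)\,\ell. \tag{2.5}$$

**Itô's formula.** Let $0\le\eta\in C^2(\mathbb T^2)$ and $\Psi\in\{F,W\}$. Put
$$X=\int\eta\big(\tfrac12|\nabla u|^2+\Psi(u)\big),\qquad \varphi=\eta(-\Delta u+\Psi'(u))-\nabla\eta\cdot\nabla u .$$
A strong solution satisfies
$$dX=\Big[-\int(m\nabla\pi+\kappa g'^2\nabla u)\cdot\nabla\varphi+\frac12\sum_k\int\eta\big(|\nabla\xi_k|^2+\Psi''(u)\xi_k^2\big)\Big]dt+dN, \tag{2.6}$$
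where $dN=-\sum_k(\int g\psi_k\cdot\nabla\varphi)\,d\beta_k$. To see this, apply Itô's formula to a spatial mollification of $u$. One can pass to the limit because, locally in time, $u$ is bounded above and below and lies in $L^4H^3\cap CW^{1,q}$ for all $q<\infty$. By Cauchy–Schwarz,
$$d\langle N\rangle\le C\Big(\int\eta\Big)\Big(\int_{\eta>0} m|\nabla\varphi|^2/\eta\Big)dt. \tag{2.7}$$

## 3. The energy estimate

The next proof uses the $\alpha$-entropy identity of [DGG]. The idea of controlling the Itô correction by such quantities appears, in one dimension, in [AS].

**Lemma 3.** For every $\varepsilon>0$ and every positive $u\in H^3(\mathbb T^2)$ with $\int u\le C_0$,
$$\int(1+u)\ell\le\varepsilon\mathcal D+C_\varepsilon(1+\mathcal E).$$

*Proof.* Put $\hat{\mathcal E}=1+\mathcal E$ and $S_\gamma=\int u^\gamma(Q+u^{-2}|\nabla u|^4)$. The Gagliardo–Nirenberg inequality gives $\int u^3\le C\|u\|_1\|u\|_{H^1}^2\le C\hat{\mathcal E}$. With (W2), this yields
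$$\int(1+u)\ell\le S_0+S_1+C\hat{\mathcal E}.$$

Let $0\le\gamma<1$. Integrate $\int u^\gamma\nabla u\cdot\nabla\Delta u$ by parts in the two possible ways and average with weights $\frac23$ and $\frac13$. Using
$$\int u^{\gamma-1}\operatorname{div}(|\nabla u|^2\nabla u)=(1-\gamma)\int u^{\gamma-2}|\nabla u|^4, \tag{3.1}$$
we obtain
$$\int u^\gamma\nabla u\cdot\nabla\mu=\int u^\gamma\Big(\tfrac23|\nabla^2u|^2+\tfrac13|\Delta u|^2+W''|\nabla u|^2\Big)+\tfrac{\gamma(1-\gamma)}3\int u^{\gamma-2}|\nabla u|^4 .$$
Also, (3.1) and Cauchy–Schwarz give $\int u^{\gamma-2}|\nabla u|^4\le C_\gamma\int u^\gamma|\nabla^2u|^2$. Since $\nabla\mu=\nabla\pi-V''\nabla u$, it follows that
$$S_\gamma\le C_\gamma\mathcal D^{1/2}\Big(\int u^{2\gamma}(u^{-3}+u^{-2})|\nabla u|^2\Big)^{1/2}+C_\gamma\int u^\gamma|\nabla u|^2. \tag{3.2}$$

By (W1) and (W2), $s^{-4}\le C(1+W'')$, so $s^{-3}+s^{-2}\le\varepsilon W''+C_\varepsilon$. Thus (3.2) with $\gamma=0$ gives $S_0\le C\varepsilon\mathcal D+C_\varepsilon\hat{\mathcal E}$.

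Now let $S=S_{5/6}$. By Hölder's inequality, $\int(u^{-3/2}+u^{1/2})\le C\hat{\mathcal E}^{3/4}$ and $\int u^{17/6}\le C\hat{\mathcal E}^{11/12}$. Applying Cauchy–Schwarz in (3.2) gives
$$S\le C\mathcal D^{1/2}S^{1/4}\hat{\mathcal E}^{3/16}+CS^{1/2}\hat{\mathcal E}^{11/24},\qquad\text{so}\qquad S\le C\big(\mathcal D^{2/3}\hat{\mathcal E}^{1/4}+\hat{\mathcal E}^{11/12}\big).$$
Morrey's inequality for $u^{17/24}\in W^{1,4}$, together with $\min u\le C_0$, gives $\|u\|_\infty\le C(1+S)^{6/17}$. Hence
$$S_1\le\|u\|_\infty^{1/6}S\le C(1+S)^{18/17}\le C\big(\mathcal D^{12/17}\hat{\mathcal E}^{9/34}+\hat{\mathcal E}\big).$$
Since $\frac{12}{17}+\frac9{34}<1$, Young's inequality finishes the proof. ∎

**Proposition 4.** For the maximal strong solution, put
$$Z=\sup_{t<T\wedge\sigma}\mathcal E+\int_0^{T\wedge\sigma}\big(\mathcal D+\|u\|_{H^2}^2\big)dt .$$
Then $\mathbb P(Z>z)\le C\exp(-cz)$, where $c,C>0$ depend only on $T$ and the structure constants.

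*Proof.* Take $\eta=1$ and $\Psi=F$ in (2.6). By (2.5), (2.7) and Lemma 3,
$$d\mathcal E\le\big(-\tfrac12\mathcal D+C(1+\mathcal E)\big)dt+dN,\qquad d\langle N\rangle\le C\mathcal D\,dt .$$
The variable $\Xi=\sup_t\big(N_t-\langle N\rangle_t/(4C)\big)$ has an exponential tail, by the exponential martingale inequality. Gronwall's lemma gives $\sup\mathcal E+\int\mathcal D\,dt\le C_T(1+\Xi)$. The $H^2$ term is controlled by Lemma 3. ∎

## 4. Concentration forces dissipation

In this section $B$ is the unit disc, $\zeta(y)=(1-|y|^2)_+$ and $\eta=\zeta^6$. Integrals are over $B$, and **all constants depend only on $L$**. For a strictly positive $u\in H^3(B)$ put
$$E=\int e,\qquad D=\int\eta u^2|\nabla\mu|^2,\qquad Y=\mu\nabla\eta-\nabla^2u\,\nabla\eta-\nabla^2\eta\,\nabla u .$$
With $\Psi=W$ in (2.6), we have $\nabla\varphi=\eta\nabla\mu+Y$.

**Lemma 5.** There is $\delta_0=\delta_0(L)>0$ with the following property. Assume (W1), $\delta\le\delta_0$, $\Lambda\delta^{4/3}\le1$, and
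$$\int|y|^2e\le\delta E. \tag{4.1}$$
Then
$$\int u^2|Y|^2/\eta\le C\big(\delta^{5/8}+\Lambda\delta^{4/3}\big)D, \tag{4.2}$$
$$E^2+E\int u^2+\int\eta u^2e+\int\eta u^{-2}|\nabla u|^6\le CD. \tag{4.3}$$

*Proof.* **Step 0: a weighted Nash inequality.** Let $j\in\{4,6\}$ and $f\in H^1(B)$, and suppose $|f|\le f_1+f_2$ with $f_1,f_2\ge0$. Put $I=\int\zeta^{j-2}f^2$ and $G=\int\zeta^j|\nabla f|^2$. We claim that
$$I\le C\Big(\|f_1\|_1G^{1/2}+\|f_1\|_1^2+\int\zeta^{j-2}f_2^2\Big). \tag{4.4}$$
The embedding $W^{1,1}_0\subset L^2$, applied to $\zeta^{j-1}f^2$, gives $\int\zeta^{2j-2}f^4\le C(IG+I^2)$. Pointwise, $f^2\le4f_2^2+(2f_1)^{2/3}|f|^{4/3}$. Since $3j-6\ge2j-2$, Hölder's inequality gives
$$I\le4\int\zeta^{j-2}f_2^2+C\|f_1\|_1^{2/3}(IG+I^2)^{1/3}.$$
Young's inequality yields (4.4).

**Step 1: coercivity.** This is a version of the Bernis–Grün inequalities [G] that is uniform in the potential. Put
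$$I_0=\int\eta u^{-2}|\nabla u|^6,\qquad I_1=\int\eta|\nabla u|^2Q,\qquad I_2=\int\eta W(u)Q,\qquad P=\int\zeta^4e^2 .$$
Integration by parts gives
$$I_0=\int u^{-1}\operatorname{div}(\eta|\nabla u|^4\nabla u)\le C\sqrt{I_0}\big(\sqrt{I_1}+\sqrt P\big).$$
Use (2.4) with $\chi=\eta|\nabla u|^2$ and drop the term $-2\int\eta|\nabla^2u\,\nabla u|^2$. This gives
$$I_1\le\sqrt{DI_0}+C\sqrt{PI_1}.$$
Next use (2.4) with $\chi=\eta W(u)$. Both $(W/u)^2$ and $W'^2$ are at most $LWW''$, so
$$I_2\le\sqrt{LDI_2}+\sqrt{LI_1I_2}+C\sqrt{PI_1}.$$
These three inequalities imply
$$\Sigma:=D+I_0+I_1+I_2\le C(D+P). \tag{4.5}$$
By (W1) we also have the pointwise bound $|\nabla e|^2+\mu^2|\nabla u|^2\le CeQ$. Therefore
$$\int\eta\big(|\nabla e|^2+|\nabla(u\mu)|^2\big)\le C\Sigma. \tag{4.6}$$

**Step 2: using the concentration.** By (4.1), at least half of $E$ lies in $B_{\sqrt{2\delta}}\subset B_{1/2}$. Thus, by Sobolev's inequality and (4.6),
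$$E\le C\delta^{5/6}\|e\|_{L^6(B_{1/2})}\le C\delta^{5/6}(\sqrt\Sigma+E).$$
Moreover, (4.4) with $j=6$ and $f=f_1=e$ gives $P\le C(E\sqrt\Sigma+E^2)$. For small $\delta_0$ we conclude, using (4.5) for the last bound, that
$$E\le C\delta^{5/6}\sqrt\Sigma,\qquad P\le C\delta^{5/6}\Sigma,\qquad \Sigma\le CD. \tag{4.7}$$

**Step 3: the terms weighted by $u^2$.** Put
$$A=\int\zeta^4u^2Q,\qquad A_*=\int\zeta^2u^2e+\delta^{5/4}\Sigma .$$
Identity (2.4) with $\chi=\zeta^4u^2$ gives $A\le C\sqrt{A_*}(\sqrt D+\sqrt{I_1}+\sqrt A)$. Hence
$$A\le C\big(\sqrt{A_*\Sigma}+A_*\big). \tag{4.8}$$
Let $\bar u$ be the mean of $u$ over $B$. Then $\|u-\bar u\|_4^2\le CE$, and
$$\bar u^2E\le2\bar u^2\int_{B_{1/2}}e\le4\int_{B_{1/2}}\big(u^2+(u-\bar u)^2\big)e\le CA_*+CE\sqrt P .$$
By (4.7), $E\sqrt P+E^2\le C\delta^{5/4}\Sigma$. It follows that
$$\|u\|_{H^1}^2E\le CA_*. \tag{4.9}$$

Now take $f=u\sqrt e$, so that $|\nabla f|^2\le C(e^2+u^2Q)$. The function $|y|^{-5/3}$ lies in $L^q(B)$ for some $q>1$. Hölder's and Sobolev's inequalities, (4.1) and (4.9) therefore give
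$$\|f\|_1^2\le\int|y|^{-5/3}u^2\int|y|^{5/3}e\le C\|u\|_{H^1}^2\,\delta^{5/6}E\le C\delta^{5/6}A_* .$$
By (4.4) with $j=4$ and $f_1=f$,
$$A_*\le C\delta^{5/12}\sqrt{A_*(A+P)}+C\delta^{5/6}A_*+\delta^{5/4}\Sigma .$$
For small $\delta_0$, Young's inequality, (4.7) and (4.8) give
$$A_*\le C\delta^{5/6}\big(\sqrt{A_*\Sigma}+A_*\big)+C\delta^{5/4}\Sigma .$$
Absorbing once more and returning to (4.8), we obtain
$$A_*\le C\delta^{5/4}\Sigma,\qquad A\le C\delta^{5/8}\Sigma. \tag{4.10}$$
Together with (4.7) and (4.9), this proves (4.3).

**Step 4: the pressure term.** This is the only step in which $\Lambda$ appears. Take $f=|y|u\mu$ and put $A'=\int\zeta^4f^2$. The identity
$$2\int\eta(u\mu)^2=-\int y\cdot\nabla\big(\eta(u\mu)^2\big)$$
and (4.6) show that $\int\eta(u\mu)^2\le C(\Sigma+A')$. Hence $\int\eta|\nabla f|^2\le C(\Sigma+A')$.

We have $|f|\le f_1+f_2$ with $f_1=\Lambda|y|e$ and $f_2=u|\Delta u|$. By (4.1) and (4.7),
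$$\|f_1\|_1\le\Lambda\delta^{1/2}E\le C\Lambda\delta^{4/3}\sqrt\Sigma .$$
Since $\Lambda\delta^{4/3}\le1$, inequality (4.4) with $j=6$ and Young's inequality give
$$A'\le C\big(A+\Lambda\delta^{4/3}\Sigma\big).$$

Finally, $|\nabla\eta|\le12\zeta^5|y|$ and $|\nabla^2\eta|\le C\zeta^4$. So $\int u^2|Y|^2/\eta\le C(A'+A+A_*)$, and (4.2) follows from (4.7) and (4.10). ∎

## 5. The Morrey estimate

In this section $m$ is of Navier type and $(u,\sigma)$ is the maximal strong solution. For $0<\alpha\le\frac14$ put
$$[e]_\alpha=\sup_{x\in\mathbb T^2,\ r\le1/4}r^{-2\alpha}\int_{B_r(x)}e\ \le\ 2\|e\|_2 .$$
Note that $e\in C([0,\sigma);L^2)$.

**Proposition 6.** There is $c_L>0$, depending only on $L$, such that the following holds with
$$\alpha=c_L\Lambda^{-3/4}.$$
For all $T,R_0,\varepsilon>0$ there is $M$, depending only on these numbers and the structure constants, such that
$$\mathbb P\Big(\|e(0)\|_2\le R_0,\ \sup_{t<T\wedge\sigma}\big([e]_\alpha+[u]_{C^\alpha}\big)>M\Big)\le\varepsilon .$$

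We need two elementary facts.

**Oscillation.** If $\int_{B_\rho(y)}|\nabla u|^2\le X(\rho/r)^{2\alpha}$ for all $y$ and all $\rho\le r$, then
$$\operatorname{osc}_{B_r(x)}u\le C\sqrt{X/\alpha} \tag{5.1}$$
with an absolute constant $C$. Indeed, for $y\in B_r(x)$, with the mean $\bar u$ and the integrals taken over $B_r(x)$,
$$|u(y)-\bar u|^2\le C\Big(\int\frac{|\nabla u(z)|}{|z-y|}dz\Big)^2\le C\int\frac{|\nabla u|^2}{|z-y|^{\alpha}}dz\int\frac{dz}{|z-y|^{2-\alpha}}\le C\cdot2Xr^{-\alpha}\cdot\frac{r^\alpha}\alpha .$$
The first factor is estimated by the layer-cake formula.

**Martingale increments.** If $N$ is a continuous martingale with $\langle N\rangle_\infty\le\Theta$, then for $\lambda,z>0$,
$$\mathbb P\Big(\sup_{s<t}\big[N_t-N_s-\lambda(\langle N\rangle_t-\langle N\rangle_s)\big]\ge z\Big)\le C(1+\lambda^2\Theta)\exp(-\lambda z). \tag{5.2}$$
To prove this, write $\lambda N=\beta_{\lambda^2\langle N\rangle}$ for a Brownian motion $\beta$. For an integer $i\in[0,\lambda^2\Theta]$, $s\in[i,i+1]$ and $t>s$,
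$$\beta_t-\beta_s-(t-s)\le\sup_{t\ge i}\big(\beta_t-\beta_i-(t-i)\big)+\sup_{i\le s\le i+1}(\beta_i-\beta_s)+1 .$$
The first supremum is exponentially distributed with rate $2$, and the second has a Gaussian tail. Summing over $i$ gives (5.2).

**Lemma 7.** There is $c_*=c_*(L)>0$ with the following property. Let $\alpha,\rho_*\in(0,\frac14]$ and $X_*,R>0$, and suppose that
$$\big(1+C_a\sqrt{X_*/\alpha}\big)\big(\alpha^{5/8}+\Lambda\alpha^{4/3}\big)\le c_*. \tag{5.3}$$
Let $\tau\le T\wedge\sigma$ be a stopping time such that, whenever $t<\tau$,
$$\|e(0)\|_2\le R,\qquad \mathcal E(t)+\int_0^t\mathcal D\le R,\qquad \sup_x\int_{B_{\rho_*}(x)}e(t)\le X_* .$$
Then $\mathbb P(\sup_{t<\tau}[e]_\alpha>M)\to0$ as $M\to\infty$. The rate depends only on $\alpha,\rho_*,X_*,R$ and the structure constants.

*Proof.* **Step 1: discretization.** Put $\eta_{r,x}=\eta((\cdot-x)/r)$ and $X_{r,x}=\int\eta_{r,x}e$. Covering $B_r(x)$ by balls of radius $r/2$ shows that $|\nabla_xX_{r,x}|\le Cr^{-1}\sup_yX_{r,y}$.

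Let $r_j=2^{-j}r_0$, where $r_0\le\rho_*$ is chosen in Step 3. By the gradient bound there are deterministic nets $\mathcal N_j\subset\mathbb T^2$, of cardinality at most $C(\alpha r_j)^{-2}$, such that
$$\sup_xX_{r_j,x}\le(1+\alpha)\max_{x\in\mathcal N_j}X_{r_j,x}. \tag{5.4}$$
Define
$$\mathcal M(t)=\sup_{j\ge0}\max_{x\in\mathcal N_j}r_j^{-2\alpha}X_{r_j,x}(t).$$
Since $e\in C([0,\sigma);L^2)$ and $\alpha\le\frac14$, the process $\mathcal M$ is continuous and the supremum is attained. Also,
$$\int_{B_\rho(y)}e\le C\mathcal M\rho^{2\alpha}\qquad(y\in\mathbb T^2,\ \rho\le r_0/2) \tag{5.5}$$
with an absolute constant. Larger balls are controlled by the energy, so it suffices to bound $\mathcal M$.

For $j\ge1$ and $x\in\mathcal N_j$, call $(j,x)$ *active* at time $t<\tau$ if
$$r_j^{-2\alpha}X_{r_j,x}(t)\ge\max\{1,(1-\alpha)\mathcal M(t)\}.$$
This condition is progressively measurable.

**Step 2: the flux into an active ball.** Fix an active pair. Write $r=r_j$, $\eta=\eta_{r,x}$ and
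$$E=\int_{B_r(x)}e,\qquad D_\eta=\int\eta u^2|\nabla\mu|^2,\qquad \mathcal D_\eta=\int\eta\,m(u)|\nabla\mu|^2 .$$
By (5.4),
$$X_{2r,x}\le\frac{1+\alpha}{1-\alpha}\,4^\alpha X_{r,x}\le(1+C\alpha)X_{r,x}.$$
The function $\zeta(y/2)^6-\zeta(y)^6$ is nonnegative everywhere and at least $(3/4)^6|y|^2$ on $B$. Hence
$$\int_{B_r(x)}r^{-2}|z-x|^2e(z)\,dz\le C\alpha E$$
with an absolute constant.

Thus the function $u(x+ry)$, with the potential $r^2W$, satisfies (4.1) with $\delta=C\alpha$. This rescaling preserves (W1) and $E$, and the quantity $D$ of Section 4 becomes $r^4D_\eta$. If $c_*$ is small, Lemma 5 applies and gives
$$\int u^2|Y|^2/\eta\le C(L)\big(\alpha^{5/8}+\Lambda\alpha^{4/3}\big)D_\eta, \tag{5.6}$$
$$E^2+\frac E{r^2}\int_{B_r(x)}u^2+\int\eta u^2e\le Cr^4D_\eta,\qquad \int\eta u^{-2}|\nabla u|^6\le CD_\eta. \tag{5.7}$$

Since the pair is active, $\mathcal Mr^{2\alpha}\le\frac43X_*$. By (5.5), (5.1) and (2.3),
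$$\frac{\sup_{B_r(x)}a(u)}{\inf_{B_r(x)}a(u)}\le\vartheta:=C\big(1+C_a\sqrt{X_*/\alpha}\big),$$
again with an absolute $C$. For $c_*(L)$ small enough, (5.3) and (5.6) now give
$$\int m|Y|^2/\eta\le\tfrac14\mathcal D_\eta. \tag{5.8}$$

**Step 3: lower-order terms.** An active pair has $E\ge r^{2\alpha}\ge r$. So (5.7) gives $E\le Cr^3D_\eta$ and $\int\eta u^2\le Cr^5D_\eta$. By (W2),
$$\int\eta\,\big(u^{-2}+W(u)\big)\le CE\le Cr^3D_\eta .$$
Interpolating between this and the last bound in (5.7), we get
$$\int\eta u^{-2}|\nabla u|^2\le Cr^2D_\eta,\qquad \int\eta u^{-2}|\nabla u|^4\le CrD_\eta .$$
By (2.4) and Cauchy–Schwarz,
$$\int\eta Q=\int\eta\nabla u\cdot\nabla\mu+\tfrac12\int\Delta\eta\,|\nabla u|^2\le CrD_\eta+Cr^{-2}E\le CrD_\eta .$$
Altogether,
$$\int\eta\,a(u)\big(\ell+u^2|\nabla u|^2\big)\le C\vartheta r_0\,\mathcal D_\eta. \tag{5.9}$$

Apply (2.6) with $\Psi=W$, and write $\nabla\pi=\nabla\mu+V''\nabla u$. By (5.8),
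$$-\int m\nabla\mu\cdot\nabla\varphi\le-\tfrac12\mathcal D_\eta,\qquad \int m|\nabla\varphi|^2/\eta\le\tfrac94\mathcal D_\eta .$$
By (2.5), (5.9) and Cauchy–Schwarz, the remaining drift terms are at most $C(\sqrt{\vartheta r_0}+\vartheta r_0)\mathcal D_\eta$. Similarly, $\mathcal D_\eta\le2\mathcal D+C\vartheta r_0\mathcal D_\eta$.

We now fix $r_0$ so small that, at active times,
$$dX_{r,x}\le-\tfrac14\mathcal D_\eta\,dt+dN,\qquad d\langle N\rangle\le C_2r^2\mathcal D_\eta\,dt,\qquad \mathcal D_\eta\le4\mathcal D. \tag{5.10}$$
The middle bound comes from (2.7).

**Step 4: the barrier.** Let $N^{j,x}=\int\mathbf 1_{\{(j,x)\text{ active}\}}\,dN$. By (5.10), $\langle N^{j,x}\rangle_\infty\le4C_2r_j^2R$.

Take $M$ so large that $(1-\alpha)M$ exceeds $1$, $2R$, and the bound $CRr_0^{-2\alpha}$ for the terms with $j=0$. Suppose that $\mathcal M$ first reaches $M$ at a time $t_2<\tau$. The supremum is then attained at some $(j,x)$ with $j\ge1$. Let $t_1<t_2$ be the last earlier time at which $r_j^{-2\alpha}X_{r_j,x}=(1-\alpha)M$.

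The pair $(j,x)$ is active throughout $[t_1,t_2]$. With $\lambda_j=(4C_2r_j^2)^{-1}$, (5.10) gives
$$\alpha Mr_j^{2\alpha}\le N^{j,x}_{t_2}-N^{j,x}_{t_1}-\lambda_j\big(\langle N^{j,x}\rangle_{t_2}-\langle N^{j,x}\rangle_{t_1}\big).$$
By (5.2) and a union bound,
$$\mathbb P\Big(\sup_{t<\tau}\mathcal M>M\Big)\le C\sum_{j\ge1}(\alpha r_j)^{-2}(1+Rr_j^{-2})\exp\big(-c\,\alpha Mr_j^{2\alpha-2}\big).$$
The right-hand side tends to $0$ as $M\to\infty$. ∎

*Proof of Proposition 6.* We apply Lemma 7 twice. The first application shows that small balls carry little energy, and the second gives the stated exponent.

By Proposition 4, choose $R\ge R_0$ with $\mathbb P(Z\ge R)\le\varepsilon/3$. Let $\tau_1$ be the first time at which $\mathcal E+\int_0^t\mathcal D\ge R$, capped at $T\wedge\sigma$. Set $\tau_1=0$ if $\|e(0)\|_2>R_0$.

First take $\rho_*=\frac14$ and $X_*=CR$, where $\int e\le C\mathcal E$. Since $\frac58>\frac12$, condition (5.3) holds for some small exponent $\alpha_1$, which depends on $R$. Lemma 7 gives $M_1$ with
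$$\mathbb P\Big(\sup_{t<\tau_1}[e]_{\alpha_1}\ge M_1\Big)\le\varepsilon/3 .$$

Next let $\tau_2=\tau_1\wedge\inf\{t:[e]_{\alpha_1}\ge M_1\}$. Choose $c_L\le\frac14$ with $2(c_L^{5/8}+c_L^{4/3})\le c_*$, and put
$$\alpha=c_L\Lambda^{-3/4},\qquad X_*=\alpha/C_a^2 .$$
Then (5.3) holds. Choose $\rho_*$ with $M_1\rho_*^{2\alpha_1}\le X_*$. Lemma 7 bounds $\sup_{t<\tau_2}[e]_\alpha$ outside an event of probability $\varepsilon/3$. The bound on $[u]_{C^\alpha}$ follows from (5.1). ∎

## 6. Proof of Theorem 2

### Part (a)

Proposition 6 applies with $L=16K^2$ and $\alpha=c_L(4Kp)^{-3/4}$. Since $\alpha p=c_L(4K)^{-3/4}p^{1/4}$, we can choose $p_0(K)\ge8$ such that $\alpha p>2$ for all $p\ge p_0(K)$.

By Propositions 4 and 6,
$$\sup_{t<T\wedge\sigma}\big(\mathcal E(u)+[u]_{C^\alpha}\big)<\infty\quad\text{a.s.}$$
By (1.2), $u$ is bounded away from zero on $[0,T\wedge\sigma)\times\mathbb T^2$. Moreover,
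$$\|u(\cdot+z)-u\|_4\le\|\nabla u\|_2^{1/2}\,[u]_{C^\alpha}^{1/2}\,|z|^{(1+\alpha)/2}.$$
Together with conservation of mass, this bounds $u$ in $B^{(1+\alpha)/2}_{4,\infty}$. By (2.1), $\sigma\ge T$ a.s. Since $T$ is arbitrary, $\sigma=\infty$. ∎

### Part (b)

We use the relative entropy method. Let $u$ be a martingale solution, let $v$ be the strong solution with the same data, and put $w=u-v$. Choose $G$ with $G''=1/m$ and define
$$\Gamma(u,v)=G(u)-G(v)-G'(v)w,\qquad \mathcal H=\int\Gamma(u,v),\qquad \varrho=m(u)-m(v)-m'(v)w .$$
For expressions $A$ and $B$ evaluated at $u$ and at $v$, the Hessian of $\Gamma$ is the bilinear form
$$\mathsf b(A,B)=m(u)\Big(\frac{A_u}{m(u)}-\frac{A_v}{m(v)}\Big)\cdot\Big(\frac{B_u}{m(u)}-\frac{B_v}{m(v)}\Big)-\varrho\,\frac{A_v\cdot B_v}{m(v)^2}.$$
Write $\nabla$ for the pair $(\nabla u,\nabla v)$. Itô's formula says that $\mathcal H-\int_0^t\mathfrak d\,ds$ is a local martingale, where
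$$\mathfrak d=-\int\mathsf b(\nabla,m\nabla\pi)-\kappa\int\mathsf b(\nabla,g'^2\nabla)+\frac12\sum_k\int\mathsf b(\xi_k,\xi_k). \tag{6.1}$$

To justify this, mollify $u$ and $v$ in space. Since $p\ge8$ and $m\ge cs^2$, Jensen's inequality bounds $\Gamma$ and its first two derivatives, evaluated at the mollified functions, in $L^\infty_tL^4_x$. The gradients and the noise coefficients lie in $L^2_tL^8_x$, and the fluxes lie in $L^2_tL^{8/5}_x$. For almost every $t$, both $u(t)$ and $v(t)$ are positive $H^3$ functions. Dominated convergence therefore applies.

We now estimate $\mathfrak d$ pathwise, allowing constants to depend on the path. Choose $h>0$ such that $v\ge2h$ on $[0,T]\times\mathbb T^2$ and $F''\ge cs^{-p-2}$ on $(0,h]$. Then $|w|\ge h$ on $\{u<h\}$.

The quantities $\|u\|_q$, $\|v\|_{W^{1,q}}$ (for $q<\infty$) and $\int u^{-p}$ are bounded in time. Interpolation between $H^{5/3}$ and $H^3$ gives $\|\nabla^2v\|_3^2\le C\|v\|_{H^3}$. Put
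$$\mathcal R=\|\nabla w\|_4^2+(1+\|v\|_{H^3})\|w\|_\infty^2,\qquad \mathcal G=\int_{u<h}u^{-p-2}|\nabla u|^2 .$$
Since $|\varrho|\le C(1+u)w^2$, every term of (6.1) containing $\varrho$ is at most $C\mathcal R$.

*The fourth-order term.* What remains of the first integral in (6.1) is $-\int U\cdot\nabla(\pi_u-\pi_v)$, where
$$U=\nabla u-\frac{m(u)}{m(v)}\nabla v .$$
We have
$$|\operatorname{div}U-\Delta w|\le C(1+u)^2\big(|\nabla w||\nabla v|+|w||\nabla v|^2+|w||\nabla^2v|\big),$$
so $\|\operatorname{div}U-\Delta w\|_2^2\le C\mathcal R$. Split the pressure difference as
$$\pi_u-\pi_v=-\Delta w+\big[F'(u\vee h)-F'(v)\big]+\big[F'(u\wedge h)-F'(h)\big].$$
The first bracket is bounded by $C|w|$. After integration by parts, it and $-\Delta w$ together contribute at most $-\frac12\|\Delta w\|_2^2+C\mathcal R$. The second bracket contributes
$$-\int_{u<h}F''(u)\nabla u\cdot U\le-c\,\mathcal G+C\int_{u<h}u^{2-p}|\nabla v|^2\le-c\,\mathcal G+C\|w\|_\infty^2 .$$
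The last step uses $|w|\ge h$ and Hölder's inequality.

*The remaining terms.* The functions $1/m$, $g/m$, $g'/m$ and $g'^2/m$ are bounded and Lipschitz on $[h,\infty)$. So on $\{u\ge h\}$ the remaining integrands are at most
$$C(1+u)^3\big(|\nabla w|^2+(1+|\nabla v|^2)w^2\big).$$
On $\{u<h\}$ they are at most
$$C\big(u^{-2}|\nabla u|^2+1+|\nabla v|^2\big)\le\varepsilon u^{-p-2}|\nabla u|^2+C_\varepsilon\big(|\nabla w|^2+(1+|\nabla v|^2)w^2\big).$$
Taking $\varepsilon$ small, we obtain $\mathfrak d\le-\frac12\|\Delta w\|_2^2+C\mathcal R$.

*Conclusion.* Since $\int w=0$, we have
$$\|w\|_\infty\le C\|w\|_1^{1/3}\|\Delta w\|_2^{2/3},\qquad \|\nabla w\|_4^2\le\varepsilon\|\Delta w\|_2^2+C_\varepsilon\|w\|_1^2 .$$
Also $\Gamma\ge c\min(w^2,|w|)$ and $\|w\|_1\le C$, so $\|w\|_1^2\le C\mathcal H$. Young's inequality yields
$$\mathfrak d\le C(1+\|v\|_{H^3}^3)\,\mathcal H .$$
Hence the progressive process $\nu=\mathfrak d_+/\mathcal H$, with $0/0=0$, is a.s. integrable on $[0,T]$. The process $\exp(-\int_0^t\nu)\mathcal H$ is a nonnegative continuous local supermartingale starting at $0$. It therefore vanishes, and $u=v$. ∎

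## 7. Proof of Theorem 1

**Approximation.** Decompose $F=W+V$ as in Section 2. Choose smooth $\widetilde W_\varepsilon$ and $V_\varepsilon$ whose derivatives of order at most two differ from those of $W$ and $V$ by at most $\varepsilon\min(1,s^{-p-2})$. Fix $\bar p>\max(p,p_0(1))$ and set
$$W_\varepsilon=\widetilde W_\varepsilon+\varepsilon s^{-\bar p},\qquad F_\varepsilon=W_\varepsilon+V_\varepsilon,\qquad a_\varepsilon=a+\varepsilon,\qquad u_{0,\varepsilon}=u_0+\varepsilon^{1/\bar p}.$$
For small $\varepsilon$, the potential $F_\varepsilon$ satisfies (P) with exponent $\bar p$ and $K_{F_\varepsilon}=1$. The mobility $m_\varepsilon=s^2a_\varepsilon$ is of Navier type. Theorem 2(a) gives global strong solutions $u_\varepsilon$.

The structure constants are uniform in $\varepsilon$. For (W1), this holds because its inequalities are preserved under sums, by Cauchy–Schwarz. For (I), use $\varepsilon u_{0,\varepsilon}^{-\bar p}\le1$ and $F(s)\le C(s^{-p}+1+s)$. The other conditions are immediate. Hence the variables $Z_\varepsilon$ of Proposition 4 have uniform exponential tails.

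**Tightness.** Put $J_\varepsilon=g_\varepsilon(u_\varepsilon)\nabla\pi_\varepsilon$, so that $\|J_\varepsilon\|^2_{L^2_{t,x}}\le Z_\varepsilon$. By (2.2) and $\|u\|_\infty\le C\|u\|_{H^1}^{2/3}\|u\|_{H^2}^{1/3}$, the flux
$$g_\varepsilon(u_\varepsilon)J_\varepsilon+\kappa g_\varepsilon'(u_\varepsilon)^2\nabla u_\varepsilon$$
is bounded in $L^{4/3}_tL^2_x$ by a polynomial in $Z_\varepsilon$. Also $\sum_k\|\xi_k\|_{H^{-1}}^2\le C(1+Z_\varepsilon)$. The Burkholder–Davis–Gundy inequality and Kolmogorov's criterion then bound all moments of $\|u_\varepsilon\|_{C^{1/4}([0,T];H^{-1})}$, uniformly in $\varepsilon$.

It follows that $(u_\varepsilon,J_\varepsilon,Z_\varepsilon,(\beta_k)_k)$ is tight in
$$C([0,T];L^2)\times H^{-1}((0,T)\times\mathbb T^2)\times\mathbb R\times C([0,T])^{\mathbb N}.$$
By Skorokhod's theorem, along a subsequence and on a new probability space, it converges a.s. to some $(u,J,Z,(\beta_k)_k)$.

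Along each path $Z_\varepsilon$ is bounded. Thus $u_\varepsilon\rightharpoonup u$ in $L^2H^2$ and $J_\varepsilon\rightharpoonup J$ in $L^2_{t,x}$. By interpolation, $u_\varepsilon\to u$ in $C_tL^q_x$ for all $q<\infty$, and in $L^2_tC_x$. Lower semicontinuity and Fatou's lemma give
$$\sup_t\mathcal E(u)+\|J\|_{L^2_{t,x}}^2+\|u\|_{L^2H^2}^2\le Z .$$
The exponential tail of $Z$ and the moments in $C^{1/4}H^{-1}$ are inherited.

**Identification of the flux.** As in [MG], we use Egorov's theorem. Fix a path. By (1.2), $\min u(t)>0$ for almost every $t$. Along a further subsequence, there are therefore sets $I\subset(0,T)$, of measure arbitrarily close to $T$, such that on $I\times\mathbb T^2$ the function $u$ is bounded above and away from zero, and $u_\varepsilon\to u$ uniformly. In $L^2(I\times\mathbb T^2)$,
$$\pi_\varepsilon\rightharpoonup-\Delta u+F'(u),\qquad \nabla\pi_\varepsilon=J_\varepsilon/g_\varepsilon(u_\varepsilon)\rightharpoonup J/g(u).$$
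Hence $J=g(u)\nabla\pi$ almost everywhere.

**Passage to the limit.** By (2.2) and Vitali's theorem, $g_\varepsilon(u_\varepsilon)\to g(u)$ and $g'_\varepsilon(u_\varepsilon)^2\to g'(u)^2$ in $L^2_{t,x}$. So the drift converges in distributions.

Independence of the Brownian increments from the past passes to the limit. Thus the $\beta_k$ are independent Brownian motions for the augmented filtration of $(u,(\beta_k)_k)$. Stochastic integrals converge in probability when the Wiener processes converge uniformly and the Hilbert–Schmidt integrands converge in $L^2(0,T)$, both in probability [DGT, Lemma 2.1]. Applying this in $H^{-1}$, we conclude that $u$ is a martingale solution with the stated bounds.

**Hölder continuity.** If $m$ is of Navier type, (2.3) holds for $a_\varepsilon$ with the same constant $C_a$. The variables $\|e_\varepsilon(0)\|_2$ are tight, because $u_0$ is positive and lies in $H^2$. By Proposition 6, $\sup_t[u_\varepsilon]_{C^\alpha}$ is tight for some $\alpha>0$ independent of $\varepsilon$. By lower semicontinuity, $\sup_t[u]_{C^\alpha}<\infty$ a.s.

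Comparing $u$ with its spatial mollification at scale $\rho$, and using the $C^{1/4}H^{-1}$ bound, we get pathwise
$$|u(t,x)-u(s,x)|\le C\rho^\alpha+C\rho^{-2}|t-s|^{1/4}.$$
Optimizing in $\rho$ gives Hölder continuity in time. ∎
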